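\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Inhomogeneous Strichartz estimates]{On the range of the inhomogeneous Strichartz estimates for the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove inhomogeneous Strichartz estimates for the Schr\"odinger equation beyond the range of Foschi and Vilela, and show that their necessary conditions are not sufficient. Up to boundary cases, we find all the estimates with time exponents $q,\tq\ge2$ in dimensions $n\ge3$, and all the possible space exponents in dimensions $n\ge5$.
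\end{abstract}
\maketitle

\section{Introduction}

This paper is about the Duhamel operator
$$
(\mathcal SF)(t)=\int_{-\infty}^t e^{i(t-s)\Delta}F(s)\,ds,\qquad F:\R\times\R^n\to\mathbb C,\quad n\ge3,
$$
and the inequality
\begin{equation}\label{main}
\|\mathcal SF\|_{L^q_tL^r_x}\le C\|F\|_{L^{\tq'}_tL^{\tr'}_x}.
\end{equation}
The inequality holds for more exponents than those obtained from the homogeneous Strichartz estimates (see T. Kato \cite{Ka}). The problem of finding all of them was raised by M. Keel and T. Tao \cite{KT}.

Invariance under dilations and time translations forces
\begin{equation}\label{scaling}
\frac1q+\frac1{\tq}=\frac n2\Big(1-\frac1r-\frac1{\tr}\Big)\le1 .
\end{equation}
By duality the pairs $(q,r)$ and $(\tq,\tr)$ can be exchanged, and the case $r=\tr$ is classical. We say that the exponents satisfy (H) if
$$
1<q,\tq<\infty,\qquad 2<r<\tr<\infty,
$$
if \eqref{scaling} holds, and if, in the case $\frac1q+\frac1{\tq}=1$, also $q\le r$ and $\tq\le\tr$. Set
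$$
D=n\Big(\frac1r-\frac1{\tr}\Big).
$$
The following result is contained in the independent works of D. Foschi and M. C. Vilela.

\begin{theorem}[\cite{F,V}]\label{FV}
Assume (H). Then \eqref{main} holds if $D<\min\{\frac2{\tq},\frac2r\}$, and fails if $D>\min\{\frac2{\tq},\frac2r+\frac2q,1\}$.
\end{theorem}

This leaves a gap in the region $\frac2r<D\le1$. It turns out that neither of the two bounds is the correct one. Define
\begin{equation}\label{Phi}
\Phi=\min\Big\{\frac2{\tq},\ \ \frac1r+\frac1{\tq},\ \ \frac1r+\frac1{2\tq}+\frac14,\ \ \frac1{2r}+\frac34\Big\}.
\end{equation}
We prove the following.

\begin{theorem}\label{main-theorem}
Let $n\ge3$. If $1\le q,r,\tq,\tr\le\infty$ and $D>\Phi$, then \eqref{main} fails. Conversely, assume (H) and one of the conditions
\begin{enumerate}
\item[(a)] $\tq\ge2$;
\item[(b)] $n\ge5$ and $\frac1q\ge\frac{n+2}2\big(\frac12-\frac1r\big)$.
\end{enumerate}
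Then \eqref{main} holds if $D<\Phi$.
\end{theorem}

\begin{remark}
For $q=\tq=2$ the threshold is $r=\frac{4n-2}{2n-3}$, while Theorem \ref{FV} requires $r>\frac{2n-2}{n-2}$. In $\R^3$ these numbers are $\frac{10}3$ and $4$.
\end{remark}

\begin{remark}
For $n\ge5$ the theorem decides, up to the boundary, for which $(r,\tr)$ there is an estimate \eqref{main} with some time exponents. The limiting line is $D=\frac1{2r}+\frac34$, strictly between the lines $D=\frac2r$ and $D=1$ of Theorem \ref{FV}.
\end{remark}

\begin{remark}
We do not treat the equality $D=\Phi$. Nor do we determine the exact range when $\tq<2$ and (b) fails.
\end{remark}

Work on \eqref{main} after \cite{F,V} includes the frequency localized approach of Y. Koh \cite{Ko}, the estimates of Y. Koh and I. Seo \cite{KS} at the corners of the Foschi--Vilela region, and the weak type estimates of N. Bez, J. Cunanan and S. Lee \cite{BCL} in critical cases. Larger ranges are known for radial functions and for spherically averaged norms. In that setting the exponent $\frac{4n-2}{2n-3}$ appears in the papers of Z. Guo and Y. Wang \cite{GW} and of Z. Guo, J. Li, K. Nakanishi and L. Yan \cite{GLNY}. The second entry of \eqref{Phi} corresponds to the radial Knapp example, and we claim no novelty for its necessity. To our knowledge, the last two entries are new, and so are the estimates with $D>\frac2r$ for functions with no symmetry.

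The summation over scales in our proof resembles the argument that P. De N\'apoli, I. Drelichman and R. Dur\'an \cite{DDD} used for fractional integrals of radial functions. There a dilation invariant inequality is reduced to a convolution on the multiplicative group, the range of exponents is read from the kernel, and Young's inequality or its weak type form concludes. Here the multiplicative variable is the scale at which $F(s)$ is concentrated, and we carry out the reduction with the decompositions of \cite{KT,F}. The kernel is no longer explicit, and most of the work goes into its decay at infinity. For this we combine the refined decoupling inequality of L. Guth, A. Iosevich, Y. Ou and H. Wang \cite{GIOW} with new bounds for the overlap of the wave packets of $\mathcal SF$. Refined decoupling has been combined with incidence bounds before, notably by H. Wang and S. Wu \cite{WW}. Our counterexample adapts the train track configuration from the distance set problem \cite{KaT,GIOW}.

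Section 2 collects the facts on wave packets that we need. Section 3 treats sources concentrated at one scale. In Section 4 we sum over the scales and construct the counterexample, which proves Theorem \ref{main-theorem}. Section 5 derives the two consequences announced in the remarks.

\section{Preliminaries}

Throughout, $J=[2,4]$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $w(x)=\langle x\rangle^{-10n}$ and $p=2+\frac4n$. The kernel of $e^{it\Delta}$ is $(4\pi it)^{-n/2}e^{i|x-y|^2/4t}$. We shall use the endpoint estimate of \cite{KT},
\begin{equation}\label{endpoint}
\|e^{it\Delta}g\|_{L^2_tL^{2n/(n-2)}_x}\lesssim\|g\|_2 .
\end{equation}

Fix a Schwartz function $\varphi$ such that $\widehat\varphi$ is supported in $[-1,1]^n$ and $\sum_{k\in\Z^n}|\widehat\varphi(\xi-k)|^2=1$. A \emph{tube} is a pair $T=(j,k)\in\Z^n\times\Z^n$, and $k$ is its \emph{frequency}. We put $x_T(t)=j+2tk$, $w_T(t,x)=w(x-x_T(t))$ and
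$$
\varphi_T(t,x)=e^{i(k\cdot x-t|k|^2)}(e^{it\Delta}\varphi)(x-x_T(t)).
$$
Each $\varphi_T$ is a free solution, and $|\varphi_T|\lesssim w_T$ for $0\le t\le4$. For a sequence $c=(c_T)$ with finite $\ell^2$ norm $\|c\|$, let
$$
u_c=\sum_Tc_T\varphi_T,\qquad \rho_c=\sum_T|c_T|^2w_T .
$$
By Fourier series, the $\varphi_T(0)$ form a Parseval frame. Thus $\|u_c(t)\|_2\le\|c\|$ for all $c$. Moreover, $u=e^{it\Delta}f$ equals $u_c$ for the sequence of its \emph{coefficients} $c_T=\langle u(t),\varphi_T(t)\rangle$, which do not depend on $t$ and satisfy $\|c\|=\|f\|_2$.

\begin{lemma}\label{orth}
Let $0\le t\le4$. For every $c$,
\begin{equation}\label{orth1}
\int_{B(x,1)}|u_c(t)|^2\lesssim\rho_c(t,x).
\end{equation}
If $c$ is the sequence of coefficients of $u$, then
\begin{equation}\label{orth2}
\rho_c(t,\cdot)\lesssim w*|u(t)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Given a real $\chi\in C_c^\infty$, let $\psi_{T,z}=w_T(t,z)^{-1}\chi(\cdot-z)\varphi_T(t)$. Integration by parts gives
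$$
|\langle\psi_{T,z},\psi_{T',z}\rangle|\lesssim w(k-k')\,w_T(t,z)\,w_{T'}(t,z).
$$
By Schur's test, $(\psi_{T,z})_T$ is a Bessel sequence, uniformly in $z$. Taking $z=x$ and $\chi=1$ on the unit ball, we get \eqref{orth1}.

Now choose $\chi$ with $\sum_{z\in\Z^n}\chi(\cdot-z)=1$. By the Cauchy--Schwarz inequality, $|c_T|^2\lesssim\sum_zw_T(t,z)|\langle u(t),\psi_{T,z}\rangle|^2$. Multiply by $w_T(t,x)$, use $w_T(t,x)w_T(t,z)\lesssim w(x-z)$, and sum in $T$ by Bessel's inequality. This gives \eqref{orth2}.
\end{proof}

We rely on two results from restriction theory. The first is the refined decoupling inequality, which builds on \cite{BD,DGL} and was also found by X. Du and R. Zhang.

\begin{theorem}[{\cite[Theorem 4.2 and Corollary 4.3]{GIOW}}]\label{refined}
Let $\mathbb W$ be a finite set of tubes with frequencies in a cube of side $\Lambda\ge2$. Let $\frac12\le|c_T|\le1$ on $\mathbb W$ and $c_T=0$ elsewhere. If $M\ge1$ and $\sum_{T\in\mathbb W}w_T\le M$ on $Y\subset J\times\R^n$, then for every $\ep>0$
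$$
\int_Y|u_c|^p\le C_\ep\Lambda^\ep M^{2/n}\,\#\mathbb W .
$$
\end{theorem}

This is the statement of \cite{GIOW} with $R=\Lambda^2$, after a Galilean transformation and the dilation $(t,x)\mapsto(\Lambda^2t,\Lambda x)$, summed over a cover by $R$-balls. Indeed, an $R^{1/2}$-cube that meets the image of $Y$ meets $O(R^{C\delta}M)$ of the tubes of radius $R^{1/2+\delta}$ used there, and $\delta>0$ can be taken arbitrarily small.

The second result is Tao's bilinear estimate, which we also state in rescaled form.

\begin{theorem}[\cite{T}]\label{bilinear}
Let $p_0>\frac{2(n+3)}{n+1}$. Suppose that the supports of $\widehat f_1,\widehat f_2$ lie in one ball of radius $O(\Lambda)$ and are at distance $\gtrsim\Lambda$ from each other. Then
$$
\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^{p_0/2}(\R^{1+n})}\lesssim\Lambda^{n-2(n+2)/p_0}\|f_1\|_2\|f_2\|_2 .
$$
\end{theorem}

We fix such a $p_0$ with $p_0<p$, so that $\delta_0=\frac{n+2}{p_0}-\frac n2>0$. Our solutions have unbounded frequencies, and the next lemma makes Theorem \ref{refined} applicable to them.

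\begin{lemma}\label{dec}
Let $c\in\ell^2$ and let $\Lambda$ be a large power of $2$. There are functions $U,E\ge0$ on $J\times\R^n$ such that $|u_c|\le U+E$ almost everywhere, $\|E\|_{p_0}\lesssim\Lambda^{-\delta_0}\|c\|$, and
\begin{equation}\label{U}
\int_{B(x,1)}U(t)^2\lesssim\rho_c(t,x),\qquad
\int_{\{\rho_c\le\mu\}}U^p\le C_\ep\Lambda^\ep\mu^{2/n}\|c\|^2\quad(\mu,\ep>0).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that the frequencies lie in one cube of side $\Lambda$. We prove the second bound in \eqref{U} for $U=|u_c|$, and may take $\mu=1$. For $A\in2^\Z$, let $c^A$ be the restriction of $c$ to $\mathbb W_A=\{T:A/2<|c_T|\le A\}$. On $Y=\{\rho_c\le1\}$ we have $\sum_{\mathbb W_A}w_T\lesssim\min(A^{-2},\Lambda^n)$. If $A\le1$, Theorem \ref{refined} gives
$$
\int_Y|u_{c^A}|^p\lesssim\Lambda^\ep\min(1,A^2\Lambda^n)^{2/n}\|c\|^2 .
$$
If $A>1$, then $|u_{c^A}|\lesssim A^{-1}$ on $Y$, and the integral is $O(A^{-4/n}\|c\|^2)$. Summing the $L^p(Y)$ norms in $A$ costs only a factor $\log\Lambda$.

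In general we argue in the manner of \cite{BG}. For a cube $Q$, let $u_Q$ be the part of $u_c$ formed by the tubes with frequency in $Q$. Let $\mathcal Q_L$ be the family of half-open cubes of side $L$ with vertices in $\frac L4\Z^n$, and put $U=\sup_{Q\in\mathcal Q_\Lambda}|u_Q|$. These cubes have bounded overlap, so \eqref{U} follows from \eqref{orth1} and the previous case.

Let $L>\Lambda$ be dyadic, $Q\in\mathcal Q_L$, and fix $(t,x)$. Divide $Q$ into $8^n$ dyadic cubes $\theta$, and let $\theta^*$ maximize $|u_\theta(t,x)|$. Some $Q'\in\mathcal Q_{L/2}$ contained in $Q$ contains $\theta^*$ and all the $\theta$ that touch it. Hence, at $(t,x)$,
$$
|u_Q|\le|u_{Q'}|+8^nE_L,\qquad E_L=\sup_{\theta,\theta'}|u_\theta u_{\theta'}|^{1/2},
$$
where the supremum is over all dyadic cubes of side $L/8$ whose distance lies in $[L/8,\sqrt nL]$. Iterating, $|u_Q|\le U+E$ with $E=8^n\sum_{L>\Lambda}E_L$. We take $Q=[-L/2,L/2)^n$ and let $L\to\infty$. Finally, by Theorem \ref{bilinear},
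$$
\|E_L\|_{p_0}^2\le\sum_{\theta,\theta'}\|u_\theta u_{\theta'}\|_{p_0/2}\lesssim L^{-2\delta_0}\|c\|^2 ,
$$
which gives the bound for $E$.
\end{proof}

\section{The case of a single scale}

We call $F$ a \emph{$(\la,\tau)$-source} if $F(s)=0$ for $s$ outside a set $S\subset[0,1]$ of measure $\tau$, and
$$
\|F(s)\|_1\le1,\qquad\|F(s)\|_\infty\le\la^n\qquad(s\in S).
$$
In this section $F$ is such a source with $\la\ge2$. We consider the free solution
\begin{equation}\label{u}
u(t)=\int_0^1e^{i(t-s)\Delta}F(s)\,ds,
\end{equation}
which equals $\mathcal SF(t)$ for $t\in J$. Its coefficients are $c_T=\iint F\,\overline{\varphi_T}$, and we write $\rho=\rho_c$. The notation $X\lessapprox Y$ means that $X\le C_\ep\la^\ep Y$ for every $\ep>0$. Our goal is the following.

\begin{theorem}\label{single}
Let $p_*=2+\frac4{n+2}$. Then
\begin{align}
\|u\|_{L^p(J\times\R^n)}&\lessapprox\tau^{\frac12}\la^{\frac{n-1}p-\frac12}&&(n\ge3),\label{I}\\
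\|u\|_{L^{p_*}(J\times\R^n)}&\lessapprox\tau^{\frac1{p_*}}\la^{\frac{2n-1}{2p_*}-\frac34}&&(n\ge4).\label{II}
\end{align}
\end{theorem}

We begin with the mass of $u$ in a ball.

\begin{lemma}\label{mass}
We have $\|c\|^2\lesssim\tau\la^{n-2}$. Moreover, for $x\in\R^n$ and $L\ge1$,
\begin{equation}\label{ball}
\sum_{|x_T(t)-x|\le L}|c_T|^2\lesssim
\begin{cases}L\la^{n-3}\log\la,&0\le t\le4,\\ L^{n-2},&t\in J.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in L^2$ be supported in a ball $B$ of radius $L$, and let $v(s)=e^{i(s-t)\Delta}g$. By the formula for the kernel, $e^{-i|y|^2/4(s-t)}v(s,y)$ has Fourier support in a ball of radius $L/(2|s-t|)$. Bernstein's inequality gives
$$
\|v(s)\|_\infty\lesssim(L/|s-t|)^{\frac{n-2}2}\|v(s)\|_{\frac{2n}{n-2}} .
$$
Since also $\|F(s)\|_{2n/(n+2)}\le\la^{(n-2)/2}$, we obtain
$$
|\langle u(t),g\rangle|\lesssim\int_S\min\Big(\la,\frac L{|s-t|}\Big)^{\frac{n-2}2}\|v(s)\|_{\frac{2n}{n-2}}\,ds .
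$$
By \eqref{endpoint} and duality,
$$
\int_B|u(t)|^2\lesssim\int_S\min\Big(\la,\frac L{|s-t|}\Big)^{n-2}ds .
$$
Letting $L\to\infty$ we get the bound for $\|c\|$. The last integral is also bounded by the right side of \eqref{ball}. The left side of \eqref{ball} is $\lesssim\int_{B(x,2L)}\rho(t)$, so \eqref{orth2} finishes the proof.
\end{proof}

\begin{lemma}\label{cubic}
We have $\sum_T|c_T|^3\lessapprox\tau\la^{n-3}$. On $J\times\R^n$ we have $\sum_T|c_T|w_T\lesssim\tau$.
\end{lemma}

\begin{proof}
Both claims start from $|c_T|\lesssim\iint|F|w_T$. By \eqref{ball} with $L=1$, we have $\rho\lessapprox\la^{n-3}$ on $[0,1]\times\R^n$. Thus $\sum|c_T|^3\lesssim\iint|F|\rho\lessapprox\tau\la^{n-3}$. For the second claim, note that if $s\in[0,1]$ and $t\in J$, then
$$
\sum_Tw_T(s,y)w_T(t,x)\lesssim\sum_kw(x-y-2(t-s)k)\lesssim1 ,
$$
and integrate against $|F(s,y)|$.
\end{proof}

The next lemma is a Kakeya type estimate in $L^2$. Its proof uses the oscillation of $u$ along each tube.

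\begin{lemma}\label{kakeya}
If $n\ge4$, then $\int_{J\times\R^n}\rho^2\lessapprox\tau\la^{n-\frac72}$.
\end{lemma}

\begin{proof}
By \eqref{orth2} and $w*w\lesssim w$,
\begin{equation}\label{K0}
\int_{J\times\R^n}\rho^2\lesssim\sum_T|c_T|^2\int_{J\times\R^n}w_T|u|^2 .
\end{equation}
Insert the kernel of the propagator in both factors of $|u|^2$ and put $x=x_T(t)+z$. With $Y=x_T(s)-y$ we have
$$
\frac{|x-y|^2}{4(t-s)}=\frac{|Y+z|^2}{4(t-s)}+k\cdot(Y+z)+(t-s)|k|^2,
$$
and the same holds at a second point $(s',y')$, with $Y'=x_T(s')-y'$. In the difference of the two phases, the terms containing $k$ do not depend on $(t,z)$. Therefore
\begin{equation}\label{K1}
\int_{J\times\R^n}w_T|u|^2\lesssim\int|F(s,y)|\,|F(s',y')|\,|K_T|\,dy\,ds\,dy'ds',
\end{equation}
where
$$
K_T=\int_J\frac{e^{i\Theta(t)}\,\Psi(\alpha(t),\zeta(t))}{(t-s)^{n/2}(t-s')^{n/2}}\,dt,\qquad
\Psi(\alpha,\zeta)=\int w(z)e^{i(\alpha|z|^2/4+z\cdot\zeta/2)}dz,
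$$
$$
\Theta=\frac{|Y|^2}{4(t-s)}-\frac{|Y'|^2}{4(t-s')},\qquad
\zeta=\frac Y{t-s}-\frac{Y'}{t-s'},\qquad
\alpha=\frac1{t-s}-\frac1{t-s'} .
$$

Fix the two points, with $\sigma=|s-s'|>0$. Let $\ell$ be the affine function with $\ell(s)=y$ and $\ell(s')=y'$, and let $d_T=\min_J|x_T-\ell|$. Since
$$
x_T(t)-\ell(t)=\frac{(t-s')Y-(t-s)Y'}{s-s'},
$$
we have $|\zeta|\gtrsim\sigma d_T$ on $J$. For $|\alpha|\le1$, integration by parts shows that $\Psi$ and its first derivatives are $O(\langle\zeta\rangle^{-2n})$. Each component $\zeta_i$ changes monotonicity at most once on $J$, so $\int_J|\zeta_i'|\langle\zeta_i\rangle^{-n}dt\lesssim1$. Hence the supremum and the total variation of the amplitude in $K_T$ are $O(\langle\sigma d_T\rangle^{-n})$.

In the variable $v=1/(t-s')$ we have
$$
4\Theta=\frac{|Y|^2v}{1+(s'-s)v}-|Y'|^2v,\qquad\text{so that}\qquad|\partial_v^2\Theta|\approx\sigma|Y|^2 .
$$
Van der Corput's lemma, or the trivial bound when $|Y|\le1$, now gives
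\begin{equation}\label{K2}
|K_T|\lesssim\sigma^{-1/2}\langle x_T(s)-y\rangle^{-1}\langle\sigma d_T\rangle^{-n}.
\end{equation}

For $H,L\ge1$, let $\mathbb W$ be the set of tubes with $|x_T(s)-y|\le H$ and $d_T\le L$. We claim that
\begin{equation}\label{K3}
\sum_{T\in\mathbb W}|c_T|^2\lesssim H\min(L,\la)^{n-3}\log\la .
\end{equation}
Note that $|2k-\ell'|\le H+L$ for these tubes. There are three cases.
\begin{enumerate}
\item[i.] If $L\ge\la$, the claim is the first bound in \eqref{ball}, at time $s$.
\item[ii.] Let $L<\la$ and $L\le H$. Each $T\in\mathbb W$ satisfies $|x_T-\ell|\le2L$ on a subinterval of $J$ of length $L/(2H)$. Integrating the second bound in \eqref{ball} over $J$, we find that the sum is $\lesssim(H/L)L^{n-2}$.
\item[iii.] Let $H<L<\la$. The frequencies of $\mathbb W$ lie in a ball of radius $L$. So the $c_T$ with $T\in\mathbb W$ do not change if we apply to $F$ a smooth Fourier cutoff adapted to a concentric ball of radius $CL$. The new function is a bounded multiple of a $(2L,\tau)$-source. The first bound in \eqref{ball}, applied to it, gives the claim.
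\end{enumerate}

We use \eqref{K3} for dyadic $H\le2\la^n$ and for $L=2^m/\sigma$, $m\ge0$. For the tubes with $|x_T(s)-y|>\la^n$ we use $\|c\|^2\lesssim\la^{n-2}$. With \eqref{K2}, this yields
$$
\sum_T|c_T|^2|K_T|\lessapprox\sigma^{-1/2}\min(\sigma^{-1},\la)^{n-3}.
$$
By \eqref{K0} and \eqref{K1}, and because $n\ge4$,
$$
\int_{J\times\R^n}\rho^2\lessapprox\tau\int_0^1\sigma^{-1/2}\min(\sigma^{-1},\la)^{n-3}d\sigma\lesssim\tau\la^{n-\frac72},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
Let $c'$ be the restriction of $c$ to any set of tubes, and apply Lemma \ref{dec} to $c'$. We may replace $E$ by $\min(E,|u_{c'}|)$. Then Lemmas \ref{mass} and \ref{cubic} give
$$
\|E\|_2+\|E\|_\infty+\Lambda^{\delta_0}\|E\|_{p_0}\lesssim\tau^{1/2}\la^{n/2}.
$$
Choose $\Lambda\approx\la^C$ with $C=C(n)$ large. By H\"older's inequality, $\|E\|_p+\|E\|_{p_*}\lesssim\tau^{1/2}\la^{-1}$, which is acceptable in both \eqref{I} and \eqref{II}. So only $U$ has to be estimated, and the factor $\Lambda^\ep$ in \eqref{U} is harmless.

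To prove \eqref{I}, split $c$ into $O(\log\la)$ pieces. One is the part where $|c_T|\le A=1/\la$. The others are the parts where $A/2<|c_T|\le A$, with $A=2^m/\la\lesssim1$ and $m\ge1$. By Lemmas \ref{mass} and \ref{cubic}, each piece $c'$ satisfies
$$
\|c'\|^2\lessapprox\tau\la^{n-3}A^{-1},\qquad\rho_{c'}\lesssim A\tau\quad\text{on }J\times\R^n.
$$
Since $A\ge1/\la$, \eqref{U} gives
$$
\int U^p\lessapprox\tau^{1+\frac2n}\la^{n-3}A^{\frac2n-1}\le\tau^{\frac p2}\la^{n-1-\frac p2},
$$
and \eqref{I} follows.

To prove \eqref{II}, take $c'=c$. For every $X\subset J\times\R^n$, H\"older's inequality gives
\begin{equation}\label{holder}
\int_XU^{p_*}\le\Big(\int_XU^2\Big)^{\frac2{n+2}}\Big(\int_XU^p\Big)^{\frac n{n+2}}.
\end{equation}
The values of $\rho(t,\cdot)$ on a unit ball are comparable, so \eqref{U} implies $\int U^2\rho\lesssim\int\rho^2$. On $X=\{\mu/2<\rho\le\mu\}$, Lemma \ref{kakeya} and \eqref{U} therefore give
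$$
\int_XU^2\lessapprox\mu^{-1}\tau\la^{n-\frac72},\qquad\int_XU^p\lessapprox\mu^{\frac2n}\tau\la^{n-2}.
$$
For $\mu=\la^{-3/2}$ both bounds hold on the whole set $\{\rho\le\mu\}$, because $\int U^2\lesssim\|c\|^2$. The powers of $\mu$ cancel in \eqref{holder}. Since $\rho\lesssim1$ on $J\times\R^n$, we need only $O(\log\la)$ such sets. Hence
$$
\int U^{p_*}\lessapprox\tau\la^{n-2-\frac3{n+2}}=\tau\la^{n-\frac12-\frac34p_*},
$$
which is \eqref{II}.
\end{proof}

\section{Proof of the main theorem}

From now on $a,b,\ta,\tb$ denote the reciprocals of $q,r,\tq,\tr$, and likewise with subscripts. We put $\gamma=\frac12-b$. Then \eqref{scaling} reads
\begin{equation}\label{sc2}
a+\ta=n\gamma+\tfrac12D\le1 .
\end{equation}
We first prove the positive part of Theorem \ref{main-theorem}, starting from an estimate at unit time separation.

\begin{lemma}\label{local}
Assume (H), (a) or (b), and $D<\Phi$. For all $(q_1,r_1,\tq_1,\tr_1)$ close to $(q,r,\tq,\tr)$ and every $F$, the function \eqref{u} satisfies
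\begin{equation}\label{loc}
\|u\|_{L^{q_1}(J;L^{r_1})}\lesssim\|F\|_{L^{\tq_1'}([0,1];L^{\tr_1'})}.
\end{equation}
\end{lemma}

\begin{proof}
Call a point $(a_0,b_0,\ta_0,D_0)$ \emph{good} if
$$
\|u\|_{L^{1/a_0}(J;L^{1/b_0})}\lessapprox\tau^{1-\ta_0}\la^{nb_0-D_0}
$$
for all $(\la,\tau)$-sources with $\la\ge2$. By H\"older's inequality the good points form a convex set. The bound for the kernel, the unitarity of $e^{it\Delta}$ and Lemma \ref{mass} show respectively that
$$
P_0=(0,0,0,0),\qquad P_1=(0,\tfrac12,0,0),\qquad P_2=(0,\tfrac12,\tfrac12,1)
$$
are good. By Theorem \ref{single}, so are
$$
P_3=\Big(\frac1p,\frac1p,\frac12,\frac1p+\frac12\Big)\quad\text{and, if $n\ge4$,}\quad
P_4=\Big(\frac1{p_*},\frac1{p_*},1-\frac1{p_*},\frac1{2p_*}+\frac34\Big).
$$

We claim that there is a good point $P=(a_0,b,\ta_0,D_0)$ with $a_0\le a$, $\ta_0\le\ta$ and $D_0>D$. Put $d=D-2b$. The inequality in \eqref{sc2} says that
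\begin{equation}\label{d}
d+2(n-1)\gamma\le1 .
\end{equation}
\begin{enumerate}
\item[i.] Let $d<0$, and set $m=\min(\ta,b)$. Then $D<2m$, and we take
$$
P=2mP_2+2(b-m)P_1+(1-2b)P_0=(0,b,m,2m).
$$

\item[ii.] Let $0\le d<\gamma$. By \eqref{d}, $2b\ge d+2(n-2)\gamma>nd$. Also $d<\ta-b$, since $D<\Phi$. So we can choose $\delta$ with $d<\delta<\min(\gamma,\frac{2b}n,\ta-b)$, and we take
\begin{align*}
P&=(n+2)\delta P_3+(2b-n\delta)P_2+2(\gamma-\delta)P_0\\
&=(\tfrac n2\delta,\,b,\,b+\delta,\,2b+\delta).
\end{align*}
It remains to see that $a\ge\frac n2\delta$. This is clear under (b). Under (a), \eqref{sc2} gives $a\ge n\gamma+b-\frac12=(n-1)\gamma\ge\frac n2\delta$.

\item[iii.] Let $d\ge\gamma$. Then $D<b+\ta$ forces $\ta>\frac12$, so (b) holds. By \eqref{d} and $n\ge5$, we have $(n+4)\gamma\le(2n-1)\gamma\le1$. Hence the points
\begin{align*}
P_2+(n+2)\gamma(P_3-P_2)&=\big(\tfrac n2\gamma,\,b,\,\tfrac12,\,b+\tfrac12\big),\\
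P_2+(n+4)\gamma(P_4-P_2)&=\big(\tfrac{n+2}2\gamma,\,b,\,1-b,\,\tfrac b2+\tfrac34\big)
\end{align*}
are good. Let $P$ be the point between them with $\ta_0=\min(\ta,1-b)$. It has $a_0\le a$ and $D_0=b+\frac14+\frac12\ta_0\ge\Phi>D$.
\end{enumerate}

Now consider the good points $(1-\eta)P+\eta(0,b',0,0)$, with $\eta>0$ small and fixed, and $0\le b'\le\frac12$. Their second coordinates fill a neighborhood of $b$. Thus, for all exponents close to the given ones, there is a good point $(a_2,b_1,\ta_2,D_2)$ with
$$
a_2<a_1,\qquad\ta_2<\ta_1,\qquad D_2>D_1:=n(b_1-\tb_1)>0 .
$$

Normalize the right side of \eqref{loc} to be $1$. Let $S_0$ be the set of times with $\|F(s)\|_{\tr_1'}\le1$. For $m\ge1$, let $S_m$ be the set where this norm lies in $(2^{m-1},2^m]$. Then $|S_m|\lesssim2^{-m/(1-\ta_1)}$. For $s\in S_m$ we split $F(s)$ according to the dyadic $\la$ such that $|F|\approx2^m\la^{n/\tr_1'}$. By Chebyshev's inequality, each piece is supported in a set of measure $O(\la^{-n})$. So
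$$
F=\sum_{m\ge0}\sum_{\la\in2^\Z}2^m\la^{-n\tb_1}F_{m,\la},
$$
where $F_{m,\la}$ is a bounded multiple of a $(\la,|S_m|)$-source. For $\la\ge2$ we use the good point just found. For $\la\le1$ we use the bound $\tau\la^{nb_1}$ that comes from $P_0$ and $P_1$, which is valid for all $\la>0$. The left side of \eqref{loc} is then at most a constant times
$$
\sum_{m\ge0}2^m|S_m|^{1-\ta_2}\Big(\sum_{\la\le1}\la^{D_1}+\sum_{\la\ge2}\la^{D_1-D_2+\ep}\Big),
$$
and all the series converge geometrically if $\ep$ is small.
\end{proof}

We can now prove \eqref{main}. Up to a null set, $\{s<t\}$ is a disjoint union of squares $I\times I'$, where $I,I'$ are dyadic intervals of the same length $\sigma$ at distance $\sigma$ or $2\sigma$. For bounded $F,G$ with compact support, let
$$
\mathcal B_{I,I'}(F,G)=\int_{I'}\int_I\langle e^{i(t-s)\Delta}F(s),G(t)\rangle\,ds\,dt .
$$
We have to bound the sum of these terms by $\|F\|_{L^{\tq'}L^{\tr'}}\|G\|_{L^{q'}L^{r'}}$. Rescaling \eqref{loc} gives
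\begin{equation}\label{resc}
|\mathcal B_{I,I'}(F,G)|\lesssim\sigma^{a_1+\ta_1-\frac n2(1-b_1-\tb_1)}
\|F\|_{L^{\tq_1'}(I;L^{\tr_1'})}\|G\|_{L^{q_1'}(I';L^{r_1'})}.
\end{equation}

Suppose first that $\beta=a+\ta<1$. Take $r_1=r$, $\tr_1=\tr$, $q_1>q$ and $\tq_1>\tq$. With $M$ the Hardy--Littlewood maximal operator in time, set
$$
f=\big(M\|F\|_{\tr'}^{\tq_1'}\big)^{1/\tq_1'},\qquad g=\big(M\|G\|_{r'}^{q_1'}\big)^{1/q_1'}.
$$
By \eqref{resc},
$$
|\mathcal B_{I,I'}(F,G)|\lesssim\int_{I'}\int_I\frac{f(s)g(t)}{|t-s|^\beta}\,ds\,dt .
$$
Since $|t|^{-\beta}\in L^{1/\beta,\infty}(\R)$, the weak type Young inequality bounds the sum by $\|f\|_{\tq'}\|g\|_{q'}$. The maximal theorem finishes this case, because $\tq_1'<\tq'$ and $q_1'<q'$.

Suppose next that $a+\ta=1$, that is, $\tq'=q$. Let $F^*_s$ be the decreasing rearrangement of $|F(s)|$. For $h\in2^\Z$, let $F_h(s)$ be the part of $F(s)$ where $F_s^*((2h)^{n/2})<|F(s)|\le F_s^*(h^{n/2})$, and set $f_h(s)=h^{n/(2\tr')}F_s^*(h^{n/2})$. Then
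$$
\|F_h(s)\|_{\tr_1'}\lesssim h^{\frac n2(\tb-\tb_1)}f_h(s),\qquad
\sum_hf_h(s)^{\tr'}\lesssim\|F(s)\|_{\tr'}^{\tr'} .
$$
Define $G_h$ and $g_h$ in the same way, with $r$ in place of $\tr$. Apply \eqref{resc} with $q_1=q$, $\tq_1=\tq$, $b_1=b\pm\frac{2\ep}n$ and $\tb_1=\tb\pm\frac{2\ep}n$. The best choice of the two signs gives
$$
|\mathcal B_{I,I'}(F_h,G_{h'})|\lesssim\kappa\Big(\frac\sigma h\Big)\kappa\Big(\frac\sigma{h'}\Big)\|f_h\|_{L^q(I)}\|g_{h'}\|_{L^{q'}(I')},
$$
where $\kappa(x)=\min(x,1/x)^\ep$. Put $\mathbf f(h)=\|f_h\|_q$ and $\mathbf g(h)=\|g_h\|_{q'}$. We sum over the squares of side $\sigma$ by H\"older's inequality. What remains involves convolutions on the multiplicative group $2^\Z$, and Young's inequality gives
$$
\sum_{I,I'}|\mathcal B_{I,I'}(F,G)|\lesssim\sum_{\sigma\in2^\Z}(\kappa*\mathbf f)(\sigma)\,(\kappa*\mathbf g)(\sigma)\lesssim\|\mathbf f\|_{\ell^q}\|\mathbf g\|_{\ell^{q'}} .
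$$
By (H) we have $\tr'\le q$ and $r'\le q'$. Hence $\|\mathbf f\|_{\ell^q}\lesssim\|F\|_{L^qL^{\tr'}}$ and $\|\mathbf g\|_{\ell^{q'}}\lesssim\|G\|_{L^{q'}L^{r'}}$. This proves \eqref{main}.

The proof of Theorem \ref{main-theorem} is completed by the following lemma.

\begin{lemma}\label{necessary}
If \eqref{main} holds, then $D\le\Phi$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer, $\la=N^2$, and let $\eta>0$ be a small constant. The known condition $D\le2\ta$ is obtained by taking for $F$ the indicator of $\{0<s<\eta\la^{-2},\ |y|<\eta/\la\}$. In that case $|\mathcal SF|\gtrsim\la^{-n-2}$ for $2\le t\le3$ and $|x|\le\la$.

For the other three conditions, let $\Omega$ be the set of $(s,y)$ such that
$$
s=mN^{-3}+\sigma,\qquad|y-\la(2mN^{-3}+\sigma)e_1|\le\eta/\la
$$
for some integer $0\le m<\eta N$ and some $0\le\sigma\le\eta N^{-3}$. This is a ball that moves with speed $\la$ during short intervals and jumps forward between them. On $\Omega$ we have $0\le s\le2\eta/\la$ and $|y|\le4\eta$. Let $F_0=\la^n\chi_\Omega$, so that $\iint F_0\approx\la^{-1}$. Let
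$$
\Gamma=\{\omega\in S^{n-1}:\ \tfrac12\le\omega_1\le\tfrac34,\ \operatorname{dist}(N\omega_1^2,2\pi\Z)\le N^{-1}\}.
$$
This set has measure $\approx N^{-1}$. Writing $\omega=x/|x|$, we claim that
\begin{equation}\label{block}
|\mathcal SF_0(t,x)|\gtrsim\la^{-1}\quad\text{if}\quad1\le t\le3,\quad\omega\in\Gamma,\quad\Big|t-\frac{|x|}{2\la\omega_1}\Big|\le\frac1N .
\end{equation}
Indeed, $x=2t\la v\omega$ with $|v-\omega_1|\le N^{-1}$. For $(s,y)\in\Omega$,
\begin{align*}
\frac{|x-y|^2}{4(t-s)}-\frac{|x|^2}{4t}&=s\la^2v^2-\la v\,\omega\cdot y+O(\eta)\\
&=mN(v-\omega_1)^2-mN\omega_1^2+\sigma N^4v(v-\omega_1)+O(\eta).
\end{align*}
The first and third terms are $O(\eta)$, and the second is within $\eta$ of $2\pi\Z$. So for small $\eta$ there is no cancellation in the integral defining $\mathcal SF_0$, and \eqref{block} follows.

For $K\in\{1,N,N^2\}$, take
$$
F(s,y)=\sum_{0\le l<K}\pm F_0(s-l/\la,y)
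$$
with independent random signs. The terms have disjoint time supports, so
$$
\|F\|_{L^{\tq'}L^{\tr'}}\lesssim(K/\la)^{1-\ta}\la^{n\tb}.
$$
For $2\le t\le3$, let
$$
X_t=\Big\{x:\ \omega\in\Gamma,\quad0\le t-\frac{|x|}{2\la\omega_1}\le\frac{\max(K,N)}\la\Big\}.
$$
Then $|X_t|\approx\la^{n-1}\max(1,K/N)$. If $x\in X_t$, then \eqref{block} applies at $(t-l/\la,x)$ for $\gtrsim\min(K,N)$ values of $l$. By Khintchine's inequality, the expectation of $|\mathcal SF(t,x)|$ is $\gtrsim\la^{-1}\min(K,N)^{1/2}$. Integrate this over $x\in X_t$ and $2\le t\le3$, and apply H\"older's inequality and \eqref{main}. We get
$$
\la^{-1}\min(K,N)^{1/2}\big(\la^{n-1}\max(1,K/N)\big)^b\lesssim(K/\la)^{1-\ta}\la^{n\tb}.
$$
As $N\to\infty$, the three values of $K$ give, in order,
$$
D\le b+\ta,\qquad D\le b+\frac{\ta}2+\frac14,\qquad D\le\frac b2+\frac34 .
$$
These are the remaining entries of \eqref{Phi}.
\end{proof}

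\section{An application to the range of the space exponents}

We first take both time exponents equal to $2$.

\begin{theorem}
Let $n\ge3$, $1\le r,\tr\le\infty$ and $\frac1r+\frac1{\tr}=\frac{n-2}n$. The inequality
$$
\|\mathcal SF\|_{L^2_tL^r_x}\le C\|F\|_{L^2_tL^{\tr'}_x}
$$
holds if $\min(r,\tr)>\frac{4n-2}{2n-3}$, and fails if $\min(r,\tr)<\frac{4n-2}{2n-3}$.
\end{theorem}

\begin{proof}
The case $r=\tr$ is in \cite{KT}, so by duality we may assume $r<\tr$. Here $D=2nb-(n-2)$, and $D-b-\frac12$ has the sign of $b-\frac{2n-3}{4n-2}$. If it is positive, then $D>\Phi$. If it is negative, then $b<\frac12$ and $\tb>0$, so (H) and (a) hold and $D<b+\frac12=\Phi$.
\end{proof}

We now leave the time exponents free. By \eqref{scaling}, the condition $\frac1r+\frac1{\tr}\ge\frac{n-2}n$ is necessary.

\begin{theorem}
Let $n\ge5$, $2<r<\tr<\infty$ and $\frac1r+\frac1{\tr}\ge\frac{n-2}n$. If
$$
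\frac{2n-1}r-\frac{2n}{\tr}<\frac32,
$$
then \eqref{main} holds for some $q,\tq$. If the left side is larger than $\frac32$, then \eqref{main} fails for all $q,\tq$.
\end{theorem}

\begin{proof}
The displayed condition says that $D<\frac b2+\frac34=1-\frac\gamma2$. So the negative statement is contained in Lemma \ref{necessary}.

For the positive one, take $a=\frac{n+2}2\gamma$ and $\ta=\frac{n-2}2\gamma+\frac D2$. Then \eqref{sc2} and (b) hold. Since $\ta\ge\frac32\gamma+\frac D2$ and $D<1-\frac\gamma2$, we have
$$
2\ta>D,\qquad b+\ta\ge\frac{1+\gamma+D}2>D,\qquad b+\frac{\ta}2+\frac14\ge\frac{3-\gamma+D}4>D .
$$
Thus $D<\Phi$, and we are done if $a+\ta<1$.

If $a+\ta=1$, then $\gamma\le\frac1n$ and $\ta=1-a\ge\frac{n-2}{2n}\ge\tb$. So (H) holds unless $a<b$. In that case we take instead $a=b$ and $\ta=1-b$. Then (H) and (b) hold and $\Phi=\frac b2+\frac34>D$, so Theorem \ref{main-theorem} applies.
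\end{proof}

\end{document}
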